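\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\E}{\mathop{\mathbb E}\nolimits}

\numberwithin{equation}{section}

\newtheorem{cor}{COROLLARY}[section]
\newtheorem{prop}[cor]{PROPOSITION}

\theoremstyle{definition}
\newtheorem{theorem}{THEOREM}
\newtheorem*{hyp}{HYPOTHESIS K}

\begin{document}
\title{\bf Twin Primes on Average Via Kakeya Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
We show that a Kakeya conjecture for arithmetic progressions, a statement
of pure combinatorics, implies the twin prime and Goldbach asymptotics for
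almost all even numbers in every interval of length $x^{\varepsilon}$.
For this purpose it can replace the Riemann Hypothesis.

\section{\bf Introduction}

For even $h>0$, Hardy and Littlewood predicted that
\begin{equation}\label{HL}
\begin{aligned}
S_h(x)&=\sum_{u\le x}\Lambda(u)\Lambda(u+h)\sim \fS(h)x,\\
R(h)&=\sum_{u<h}\Lambda(u)\Lambda(h-u)\sim \fS(h)h,
\end{aligned}
\end{equation}
where
$$
\fS(h)=\prod_{p\mid h}\Bigl(1-\frac1p\Bigr)^{-1}
\prod_{p\nmid h}\Bigl(1-\frac1{(p-1)^2}\Bigr).
$$
Heath-Brown [H-B], and later Friedlander and Iwaniec [FI], deduced the first
formula, in suitable ranges, from the existence of exceptional characters.
Those characters have now been ruled out [O1], [Gr]. This leaves the older
question of how short an average over $h$ is enough for \eqref{HL}.

Matom\"aki, Radziwi{\l}{\l} and Tao [MRT] obtained \eqref{HL} for almost all
$h$ in intervals of length $x^{8/33+\varepsilon}$. A result of this kind
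contains the prime number theorem for almost all intervals of the same length,
for which Guth and Maynard [GM] reached the exponent $2/15$. Arbitrarily small
exponents have required unproved analytic input, such as the Generalized
Riemann Hypothesis [KPP] or, for primes in intervals, the density hypothesis.
The latter would follow from Montgomery's large values conjecture.

Bourgain [B1], [B2] discovered that Montgomery's conjecture implies the Kakeya
conjecture, by way of unions of arithmetic progressions. The Kakeya problem has
since been viewed as a first obstacle on that road, see [T]. We prove that for
the question above it is the only obstacle. The form we need is the following.

\begin{hyp}
Fix $0<\kappa<1$ and $A\ge 0$. Let $\ell$ be a sufficiently large prime and
$k=[\ell^{\kappa}]$. Suppose $\Omega\subset{\mathbb F}_{\ell}$ and that for
every $d\ne0$ some progression $a+d,\ldots,a+kd$ has at least
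$k(\log \ell)^{-A}$ of its terms in $\Omega$. Then $|\Omega|\ge\ell^{1-\kappa}$.
\end{hyp}

The case $A=0$ follows from the arithmetic Kakeya conjecture of Katz and Tao
[KT], [GR]. Allowing a logarithmic density is the discrete counterpart of
passing from Minkowski dimension to Hausdorff dimension.

\begin{theorem}
Assume Hypothesis K and fix $\varepsilon>0$. As $x\to\infty$ we have
\begin{equation}\label{twin}
\sum_{h_0<h\le h_0+Y}\bigl|S_h(x)-\fS(h)x\bigr|=o(xY),
\end{equation}
\begin{equation}\label{gold}
\sum_{x<h\le x+Y}\bigl|R(h)-\fS(h)h\bigr|=o(xY),
\end{equation}
uniformly for $x^{\varepsilon}\le Y\le x$ and $0\le h_0\le x$.
\end{theorem}

Since $\fS(h)$ has mean value one, \eqref{twin} evaluates the second moment of
$\psi(u+Y)-\psi(u)$ for $Y\le x^{1/2}$. Together with \eqref{gold} this gives

\begin{cor}
Assume Hypothesis K and fix $0<\varepsilon\le1/2$. Almost all intervals
$(u,u+x^{\varepsilon}]$ with $u\le x$ contain $(1+o(1))x^{\varepsilon}/\log x$
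primes. For every large $x$, almost all even numbers in
$(x,x+x^{\varepsilon}]$ are sums of two primes.
\end{cor}

We stress that these results are conditional and that they do not reach any
individual $h$. The hypothesis is used once, in Section 4. About $L$-functions
we need only the Vinogradov--Korobov region and Siegel's theorem.

Our argument plays an upper bound for a trace against a lower bound for a
multiplicity, as in Sarnak and Xue [SX] and Bourgain and Gamburd [BG].
Hypothesis K shows that the operator attached to the inequality
$|mn'-m'n|\le H$ has few large eigenvalues. On the other hand, if the products
$mn$ are badly distributed then we obtain many large eigenvalues, by dilating
with small primes $p\mid m$. Small prime factors are also the basis of the
method of Matom\"aki and Radziwi{\l}{\l} [MR], but our variable $m$ has none.
The main point, proved unconditionally in Section 5, is that after one
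application of duality it may be taken to have one.

\section{\bf Reduction to Bilinear Forms}

Put $L=\log x$. By subdividing the range and decreasing $\varepsilon$ we may
assume $Y\le x^{1/2}$. Odd $h$ contribute negligibly. Let $\cH$ be the set of
even $h$ in the range of \eqref{twin} or of \eqref{gold}. For $f$ supported on
$[1,x]$ put
$$
E(f)=\sum_{h\in\cH}\Bigl|\sum_{u\le x}f(u)\bigl(\Lambda(h\pm u)-\fS(h)\bigr)\Bigr|,
$$
with the upper sign for \eqref{twin} and the lower sign for \eqref{gold}. The
Brun--Titchmarsh inequality gives
\begin{equation}\label{BT}
E(f)\ll_{\varepsilon}Y\|f\|_1 .
\end{equation}
It is therefore enough to show that $E({\bf 1}_{\mathbb P})=o(xY/L)$, where
${\bf 1}_{\mathbb P}$ is the characteristic function of the primes up to $x$.

We use the sieve of Duke, Friedlander and Iwaniec [DFI]. Fix a small $\eta>0$
and put $z_1=x^{\eta^2}$, $z_2=x^{1/3-\eta}$. Let $\rho(u,z)$ be one if $u$ is
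a positive integer with no prime factor below $z$, and zero otherwise. Put
$$
b_z(u)=\sum_d\mu(d)\rho(u/d,z),
$$
where $d$ runs over $1$ and the primes in $[z_2,x^{1/2-\eta})$. For $u\le x$ we
have $|b_z(u)|\le4$. If $x^{1-2\eta}<u\le x$ then
$b_{z_2}(u)={\bf 1}_{\mathbb P}(u)$, unless $u$ is a product of two primes
$\ge x^{1/2-\eta}$ or of three primes $\ge z_2$. Hence
$\|b_{z_2}-{\bf 1}_{\mathbb P}\|_1\ll\eta x/L$. Buchstab's identity gives
\begin{equation}\label{buch}
b_{z_2}(u)=b_{z_1}(u)-\sum_{\substack{mn=u,\ n\ {\rm prime}\\ z_1\le n<z_2}}b_n(m).
\end{equation}

To the first term we apply, for each $d$, the fundamental lemma of the sieve
with level $x^{\eta/2}$. The remainders have moduli at most $x^{1/2-\eta/2}$
and are covered by the Bombieri--Vinogradov theorem. The few primes $d\mid h$
are negligible. Since
$$
\prod_{p<z_1,\ p\nmid h}\Bigl(1-\frac1{p-1}\Bigr)\sim
\fS(h)\prod_{p<z_1}\Bigl(1-\frac1p\Bigr),
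$$
the main terms cancel, and
$E(b_{z_1})\ll\eta^{-2}e^{-1/(2\eta)}xY/L\ll\eta xY/L$.

In the second term of \eqref{buch} we split the range of $n$ into $O(L^3)$
intervals $[N,N')$ with $N'\le(1+L^{-2})N$. We replace $b_n$ by $b_N$, and the
condition $mn\le x$ by $xL^{-2}/N\le m\le x/N'$. This affects only those $u$
which have two prime factors in one interval, or satisfy $u\le2xL^{-2}$ or
$u\ge(1-L^{-2})x$. The change has $\ell^1$-norm $O_{\eta}(xL^{-2})$. Finally we
split the range of $m$ dyadically. By \eqref{BT}, on letting $\eta\to0$, we
conclude

\begin{prop}\label{red}
To prove Theorem 1 it suffices to show, for each fixed $\eta>0$, that
$E(f)\ll xYL^{-6}$ for every $f=\beta*c$ supported on $[1,x]$ and of the
following kind. The function $c$ is the characteristic function of the primes
in a subinterval of $[N,2N]$. The function $\beta$ is bounded by one and
supported on integers in $[M,2M]$ with no prime factor below $z_1$. Moreover
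$z_1\le N\le z_2$ and $xL^{-2}\le MN\le x$.
\end{prop}

\section{\bf Lattice Points Near a Line}

In this section and the next we fix $\vartheta>0$ and suppose
\begin{equation}\label{par1}
x^{\vartheta}\le H\le N^{1/2},\qquad N^2\le M,\qquad MN\le x .
\end{equation}
From now on the implied constants may depend on all fixed exponents. We regard
$mn'-m'n$ as the determinant of the vectors $(m,n)$ and $(m',n')$, a point of
view which is also basic to [O2] and [Hu]. For $y\asymp M/N$ define
$$
\|(m,n)\|_y=\max\bigl(|n|/N,\ |m-yn|N/H\bigr).
$$
The unit ball has area $4H$, and
\begin{equation}\label{det}
|\det(v,v')|\le2H\|v\|_y\|v'\|_y .
\end{equation}
Call $y$ {\it regular} if every nonzero integer vector has norm exceeding
$H^{-3/4}$. In that case Minkowski's second theorem provides a basis
$e_1,e_2$ of ${\mathbb Z}^2$ with norms
$$
H^{-3/4}<\lambda_1\le\lambda_2\ll H^{-1/4},\qquad
\lambda_1\lambda_2\asymp H^{-1}.
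$$
By \eqref{det}, a vector $a_1e_1+a_2e_2$ of bounded norm has
$a_i\ll\lambda_i^{-1}$. So there are $O(H)$ such vectors.

Let $\cM$ be the set of integers in $[M/100,100M]$. For $\cC\subset\cM$ put
$$
\nu_{\cC}(y)=\#\{(m,n):\ m\in\cC,\ N\le n\le2N,\ |m-yn|\le H/N\}.
$$
Each pair $(m,n)$ is counted on an interval of length $\asymp H/N^2$. Two pairs
counted at the same $y$ have $m'n=mn'+O(H)$. By Shiu's bound [Sh] for the
divisor function in short intervals, for given $m$ this inequality has $O(NHL)$
solutions. Only $Nx^{o(1)}$ of them have $m'n=mn'$.

Suppose next that $(m,n)$ is counted at an irregular $y$, and let
$(m',n')\neq0$ have norm at most $H^{-3/4}$. Then $m'n'\ne0$ and
$|n'|\le NH^{-3/4}$, and $m'n=mn'+O(H^{1/4})$ by \eqref{det}. For given $m$
this leaves at most $NH^{-1/2}x^{o(1)}$ values of $n$. Moreover
$\nu_{\cC}(y)\ll H$ unless the points counted are all proportional. This is
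because a symmetric convex body with two independent lattice points has
$O({\rm area})$ lattice points. We have proved

\begin{prop}\label{cells}
For regular $y$ we have $\nu_{\cC}(y)\ll H$. Furthermore
$$
\int\nu_{\cC}\ll\frac{|\cC|H}{N},\qquad
\int\nu_{\cC}\,\nu_{\cM}\ll\frac{|\cC|H^2L}{N},\qquad
\int_{\rm irregular}\nu_{\cC}^2\ll\frac{|\cC|H^{3/2}x^{o(1)}}{N}.
$$
\end{prop}

\section{\bf Counting the Large Eigenvalues}

We assume Hypothesis K in this section. Our first aim is to improve the second
bound of Proposition \ref{cells} for pairs taken from a thin set. Fix
$\gamma,A>0$ and suppose, to reach a contradiction, that
\begin{equation}\label{thin}
|\cC|\le Mx^{-\gamma},\qquad \int\nu_{\cC}^2>L^{-A}|\cC|H^2/N .
\end{equation}
Put $D=H^{1/8}$, fix an integer $r$ with $D^r\ge x^{10}$, and put
$\kappa=\min(\vartheta/20,\gamma/(4r))$. Take a prime $\ell\in(x,2x]$ and let
$k=[\ell^{\kappa}]$.

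Let $S$ be the set of regular $y$ with $\nu_{\cC}(y)\ge HL^{-A-1}$. It is a
union of $O(x)$ intervals. By Proposition \ref{cells} it carries at least half
of the integral in \eqref{thin}. Writing $|S|_{\times}$ for its measure with
respect to $dy/y$, we get from the same proposition
\begin{equation}\label{measS}
|S|_{\times}=x^{o(1)}|\cC|/M .
\end{equation}

Let $\cD$ be the set of $d\in[1,\ell)$ for which some progression
$a+d,\ldots,a+kd$ has at least $k(\log\ell)^{-A-2}$ terms in $\cC$. A random
choice shows that $O(\ell L/|\cD|)$ dilates of $\cD$ cover
${\mathbb F}_{\ell}^*$, if $\cD$ is not empty. Hypothesis K applies to the
union of the corresponding dilates of $\cC$, and gives
\begin{equation}\label{kak}
|\cD|\ll x^{\kappa}L|\cC| .
\end{equation}

Let $y\in S$ and let $w$ be any integer vector with $\|w\|_y\le1/k$. Each point
counted by $\nu_{\cC}(y)$ can be written in $k$ ways as $v+iw$ with
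$1\le i\le k$ and $\|v\|_y\le3$. There are only $O(H)$ such $v$. So for some
$v$ the points $v+iw$ are counted for $\gg kL^{-A-1}$ values of $i$. Hence the
first coordinate of $w$, if positive, lies in $\cD$.

We use this for vectors $w=(m,dn)$, where $d$ is an integer in $(D,2D]$. These
form a lattice of index $d$ which contains $de_1$ and $de_2$, so it has a
fundamental domain of diameter $O(DH^{-1/4})=o(1/k)$. It therefore has
$\gg H/(k^2D)$ points with $N/(2k)<dn\le N/k$ and $|m-ydn|\le H/(kN)$. Thus the
function
$$
\nu_1(z)=\#\Bigl\{(m,n):\ m\in\cD,\ \frac{N}{4kD}<n\le\frac{N}{kD},\
|m-zn|\le\frac{H}{kN}\Bigr\}
$$
is $\gg H/(k^2D)$ at every point of $S'=\bigcup_{D<d\le2D}dS$. On the other
hand $\int\nu_1\ll|\cD|H/(kN)$. Since $z\asymp DM/N$ on $S'$, we deduce by
\eqref{measS} and \eqref{kak} that
\begin{equation}\label{upper}
|S'|_{\times}\ll k|\cD|/M\ll x^{2\kappa+o(1)}|S|_{\times}.
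\end{equation}

However, a thin set must grow under these dilations. Let $s$ be the
characteristic function of $\log S$, and let $Z(t)$ be the mean of $d^{it}$
over $D<d\le2D$. The mean of the translates of $s$ by $\log d$ is supported on
$\log S'$. So the Cauchy inequality and Plancherel's formula give
$$
|S|_{\times}^2\ll|S'|_{\times}\int|\hat s(t)Z(t)|^2dt .
$$
The range $|t|>x^{10}$ is negligible because $\hat s(t)\ll x/|t|$. In the rest
we have $|\hat s|\le|S|_{\times}$, and $\int|Z|^{2r}\ll x^{o(1)}$ by the mean
value theorem for Dirichlet polynomials. H\"older's inequality bounds the
integral by $|S|_{\times}^{1+1/r}x^{o(1)}$. Hence
$|S'|_{\times}\gg x^{\gamma/r-o(1)}|S|_{\times}$, contrary to \eqref{upper}.
This proves

\begin{prop}\label{small}
Assume Hypothesis K and \eqref{par1}. Fix $\gamma,A>0$. If $x$ is large and
$|\cC|\le Mx^{-\gamma}$ then $\int\nu_{\cC}^2\le L^{-A}|\cC|H^2/N$.
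\end{prop}

We pass from thin sets to eigenvalues in the manner of [ABS]. The matrix
$$
W(m,m')=\frac{N}{H^2}\int\nu_{\{m\}}\nu_{\{m'\}},\qquad m,m'\in\cM,
$$
is positive semidefinite and has nonnegative entries. Its row sums, and hence
its norm, are $O(L)$.

Let $F\ge0$ be a function on $\cM$. Write $F=F_1+F_2$, where $F_1$ is the part
on which $F>x^{\gamma}\|F\|_1/M$. Then
$\|F_2\|_2\le x^{\gamma/2}M^{-1/2}\|F\|_1$. The function $F_1$ has at most
$Mx^{-\gamma}$ nonzero values, say $a_1\ge a_2\ge\cdots$. Applying Proposition
\ref{small}, with any fixed exponent $A_1$, to its level sets, we get
$$
\langle WF_1,F_1\rangle^{1/2}\le L^{-A_1/2}\sum_i(a_i-a_{i+1})\sqrt i
\ll L^{(1-A_1)/2}\|F\|_2 .
$$
Also $\|WF_1\|_2^2\le\|W\|\langle WF_1,F_1\rangle$. So for any fixed $A_2$ and
large $x$,
$$
\|WF\|_2\le L^{-A_2}\|F\|_2+L^2x^{\gamma/2}M^{-1/2}\|F\|_1,\qquad
\|WF\|_1\le L^2\|F\|_1 .
$$
Take $J=[\gamma L/((A+3)\log L)]$ and $A_2=2(A+3)/\gamma$, so that
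$L^{-A_2J}\le1/x$. We iterate $J$ times, starting from each point mass, and
find
$$
{\rm tr}\,W^{2J}\ll J^2L^{4J}x^{\gamma}.
$$
If $W'$ is Hermitian with entries $O(W(m,m'))$ then
${\rm tr}\,W'^{\,2J}\le L^{2J}{\rm tr}\,W^{2J}$. Hence $W'$ has
$\ll J^2L^{2J(A+3)}x^{\gamma}\le J^2x^{3\gamma}$ eigenvalues exceeding $L^{-A}$.
As $\gamma$ is arbitrary, we conclude

\begin{prop}\label{rank}
Assume Hypothesis K and \eqref{par1}. Fix $\gamma,A>0$. For large $x$, a
Hermitian matrix with entries $O(W(m,m'))$ has norm $O(L)$ and has at most
$x^{\gamma}$ eigenvalues exceeding $L^{-A}$.
\end{prop}

\section{\bf Insertion of a Small Prime}

This section is unconditional. Here and in the next section we put $X=MN$,
$T=X/H$, and suppose
\begin{equation}\label{par2}
x^{\vartheta}\le H\le N^{1/2},\qquad N\le x^{1/3-\eta},\qquad
xL^{-2}\le X\le x .
\end{equation}
Let $c$ be supported on the primes in $[N,2N]$, with $|c|\le1$. Fix a smooth
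even $w\ge0$ supported on $[-1/4,1/4]$ with $\int w=1$, and put
$w_T(u)=Tw(Tu)$. For $G\in L^2({\mathbb R})$ and $m\ge1$ define
$$
\cA G(m)=\frac1N\sum_nc(n)\,(G*w_T)\Bigl(\log\frac mn\Bigr).
$$
Fix an even integer $j$ with $H^{(j-1)/4}\ge x$. Put
$P=\min(x^{\vartheta/4},x^{\eta/(2j)})$, let $\cP$ be the set of primes in
$(P,2P]$, and put
$$
\omega(m)=\sum_{p\in\cP}\Bigl({\bf 1}_{p\mid m}-\frac1p\Bigr).
$$
This is bounded for $1\le m\le x$. We are going to estimate
$$
\Sigma=\sum_m\omega(m)|\cA G(m)|^2
$$
when $|G|\le1$ and $G$ is supported on $|u-\log(M/N)|\le2$. The values of
$\omega$ will serve as random signs on the edges of a fixed graph; compare
[BL] and [HR].

Write $\Phi(y)=(G*w_T)(\log y)$ and open the square. Only $m\asymp M$ occur.
The terms with $n_1=n_2$ or $(m,n_1n_2)>1$ contribute $O(M/N)$. Put
$\Delta=H^{1/2}/N^3$. If $|V-m/(n_1n_2)|\le\Delta$ then, since
$(G*w_T)'\ll T$,
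$$
\Phi(m/n_1)=\Phi(Vn_2)+O(H^{-1/2}),\qquad
\Phi(m/n_2)=\Phi(Vn_1)+O(H^{-1/2}).
$$
Averaging over $V$ and writing $\xi_V(n)=\bar c(n)\Phi(Vn)$, we obtain
\begin{equation}\label{sigma}
\Sigma=\frac1{2\Delta N^2}\int\sum_{n_1\sim n_2}\omega(m)\,
\overline{\xi_V(n_1)}\,\xi_V(n_2)\,dV+O(MH^{-1/2}).
\end{equation}
Here $n_1\sim n_2$ means that $n_1,n_2$ are distinct primes in $[N,2N]$ and
that there is an integer $m$, necessarily unique, with $(m,n_1n_2)=1$ and
$|V-m/(n_1n_2)|\le\Delta$.

The graph so defined depends only on $V$ modulo one. Write $V=v+b$ with
$0\le v<1$, where $b$ runs over a block of $K\asymp M/N^2$ consecutive integers
of size $\asymp M/N^2$. Note that $K\gg x^{3\eta}L^{-2}$. For given $v$, the
integer $m$ attached to an edge $e=\{n_1,n_2\}$ is a linear form
$$
m_e(b)=m_e(0)+bn_1n_2 .
$$
Distinct edges give forms which are not proportional, because the fractions
$m_e(0)/(n_1n_2)$ are reduced and have different denominators. The number
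$E_v$ of edges satisfies $\int_0^1E_v\,dv\ll NH^{1/2}$.

We claim that if $e_1$ differs from each of $e_2,\ldots,e_{2j}$ then
\begin{equation}\label{indep}
\frac1K\sum_b\prod_{i\le2j}\omega\bigl(m_{e_i}(b)\bigr)\ll P^{-1}.
\end{equation}
Expand the product as a sum over $p_1,\ldots,p_{2j}$. Replacing each average by
one over a full period costs $O(P^{4j}/K)=O(1/P)$ in all. The complete average
factors over the distinct primes. These do not divide the leading coefficients,
so the factor at $p$ is $O(1/p)$. Consider the factor at $p=p_1$. It vanishes
if $p$ occurs only once. Otherwise it is $O(p^{-2})$, unless $p$ divides the
resultant of $m_{e_1}$ and some other $m_{e_i}$. These resultants are nonzero
integers of size $x^{O(1)}$, so they have $O(1)$ prime factors in $\cP$.
Summing over the primes gives \eqref{indep}.

Now fix $v$ and put $d=H^{1/4}$. By repeatedly deleting vertices of degree
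less than $d$ we lose $O(Nd)$ edges and are left with a graph of minimum degree
at least $d$, which we may suppose nonempty. Let $n_0,\ldots,n_j$ be the
stationary simple random walk on it. Let $\Pi_b$ be the product of
$\omega(m_e(b))$ over its $j$ steps, and put
$$
\varrho_b=\bigl|\E\,\omega(m_{\{n_0,n_1\}}(b))\,
\overline{\xi_V(n_0)}\,\xi_V(n_1)\bigr| .
$$
The transition operator weighted by $\omega$ is self-adjoint for the stationary
measure, and $|\xi_V|\le1$. As $j$ is even, the spectral theorem gives
$$
\varrho_b^{\,j}\le\E\,\Pi_b\,\overline{\xi_V(n_0)}\,\xi_V(n_j)
\le\E\,\bigl|\E(\Pi_b\mid n_0,n_j)\bigr| .
$$
Hence $\varrho_b^{\,2j}\le\E\,\Pi_b\Pi'_b$. Here $\Pi_b'$ belongs to a second
walk with the same endpoints, independent of the first given those endpoints.
The law of this pair of walks does not depend on $b$.

Either walk repeats an edge with probability at most $j^2/d$. Given the first
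walk, at most $j^j$ walks from $n_0$ use only its edges, and each has
probability at most $d^{-j}$ given $n_0$. Summing over the possible $n_j$, we
see that the two walks have the same set of edges with probability at most
$j^jNd^{-j}\ll1/d$. In all other cases some edge is used exactly once and
\eqref{indep} applies. Since $d\ge P$, the mean of $\varrho_b$ over $b$ is
$O(P^{-1/(2j)})$.

Thus the inner sum in \eqref{sigma} is $\ll Nd+E_vP^{-1/(2j)}$ on average over
$b$. Integrating over $v$ we conclude

\begin{prop}\label{dens}
Assume \eqref{par2}. If $G$ is supported on $|u-\log(M/N)|\le2$ then
$$
\sum_{p\in\cP}\sum_m|\cA G(pm)|^2=\Bigl(\sum_{p\in\cP}\frac1p\Bigr)
\sum_m|\cA G(m)|^2+O\bigl(M\|G\|_{\infty}^2P^{-1/(2j)}\bigr).
$$
\end{prop}

\section{\bf A Mean Value Estimate}

We keep the notation of Section 5 and assume Hypothesis K. Let $\beta$ be
supported on $[M,2M]$ with $|\beta|\le1$, and put
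$$
B(t)=\frac1M\sum_m\beta(m)m^{it},\qquad C(t)=\frac1N\sum_nc(n)n^{it}.
$$
Write $P^{1/(2j)}=x^{\lambda}$, fix integers $s$, $r$ with $N^s\ge x$ and
$P^r\ge x^2$, and put $\sigma=\lambda/(30s)$. Let $\cV$ be the set of
$|t|\le x$ with $|C(t)|>x^{-\sigma}$. By the discrete mean value theorem for
$C^s$ (see [IK], Chapter 9), it is covered by $R\ll x^{3s\sigma}=x^{\lambda/10}$
unit intervals. Since $M\ge x^{2/3}$, the Hal\'asz--Montgomery inequality
([IK], Theorem 9.6) gives
\begin{equation}\label{HM}
\int_{\cV}|B(t)|^2dt\ll\bigl(1+Rx^{1/2}/M\bigr)L\ll L .
\end{equation}

For the other $t$ we consider
$$
g(u)=\frac1X\sum_{m,n}\beta(m)\bar c(n)\,w_T\Bigl(u-\log\frac mn\Bigr).
$$
Its Fourier transform is $\hat g(t)=B(t)\overline{C(t)}\hat w(t/T)$, and
$\hat w(t/T)\ge1/2$ for $|t|\le T$. We have $g(u)\ll\nu_{\cM}(e^u)/H$. Let
$g^{\flat}$ be the restriction of $g$ to those $u$ for which $e^u$ is
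irregular. By Proposition \ref{cells},
$$
\|g-g^{\flat}\|_{\infty}\ll1,\qquad\|g^{\flat}\|_2^2\ll H^{-1/3},\qquad
\|g\|_2\ll1 .
$$

Write $g=g_1+g_2$, where $\hat g_2$ is the restriction of $\hat g$ to $\cV$.
Our task is to bound $\|g_1\|_2$. Take a smooth cutoff $\phi$, supported on
$|u-\log(M/N)|\le2$ and equal to one on $|u-\log(M/N)|\le1$, so that
$\phi g=g$. Put
$$
G=\phi g_1-g^{\flat}=(g-g^{\flat})-\phi g_2 .
$$
Then $\|G\|_2\ll1$ and $\|G\|_{\infty}\ll x^{\lambda/10}$. Also
$\langle G,g\rangle=\|g_1\|_2^2+O(H^{-1/6})$, while
$\langle G,g\rangle=M^{-1}\sum_m\bar\beta(m)\cA G(m)$. By Cauchy's inequality,
\begin{equation}\label{dual}
\|g_1\|_2^4\ll\frac1M\sum_m|\cA G(m)|^2+H^{-1/3}.
\end{equation}

Put $G_p(u)=G(u+\log p)$, so that $\cA G(pm)=\cA G_p(m)$. For $p\in\cP$ this
vanishes unless $m\in[M'/100,100M']$, where $M'=M/P$. Let $\cA'$ be the
operator $(M')^{-1/2}\cA$ with $m$ restricted to this range. It is the same
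operator for every $p$. Let $\E_p$ denote the mean over $\cP$. Proposition
\ref{dens} and \eqref{dual} give
\begin{equation}\label{many}
\|g_1\|_2^4\ll\E_p\|\cA'G_p\|_2^2+x^{-\lambda/2}.
\end{equation}

The $(m,m')$ entry of $\cA'\cA'^*$ is $O(P/(NH))$ times the number of pairs
$n,n'\in[N,2N]$ with $|\log(mn'/m'n)|\le1/(2T)$. Put $H'=400H/P$. For such a
pair $|m/n-m'/n'|\le H'/(4N^2)$. So the entry is $O(W(m,m'))$, where $W$ is
formed with the parameters $M',N,H'$. These satisfy \eqref{par1} with
$\vartheta/2$ in place of $\vartheta$. We expand $G_p$ in the singular vectors
of $\cA'$ and apply Proposition \ref{rank} with $\gamma=\sigma/r$. This gives,
for any fixed $A$,
\begin{equation}\label{few}
\E_p\|\cA'G_p\|_2^2\ll L^{-2A}+Lx^{\sigma/r}
\sup_{\|e\|_2=1}\E_p|\langle G_p,e\rangle|^2 .
\end{equation}

It remains to see that the translates $G_p$ are spread out. The part
$g^{\flat}$ of $G$ contributes $O(H^{-1/3})$ to the supremum. By duality, the
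part $\phi g_1$ contributes
$$
\ll\sup_a\int|\widehat{\phi g_1}(t)|^2|Z_a(t)|^2dt,\qquad
Z_a(t)=\E_p\,a_pp^{-it},\quad\E_p|a_p|^2\le1 .
$$
We have $\widehat{\phi g_1}\ll x^{-\sigma}$ everywhere, and the range $|t|>x^2$
is negligible by the decay of $\hat w$ and $\hat\phi$. Over $|t|\le x^2$ the
mean value theorem gives $\int|Z_a|^{2r}\ll L^r$. By H\"older's inequality the
integral is $O(x^{-2\sigma/r}L)$. So the last term in \eqref{few} is
$O(x^{-\sigma/r}L^2)$, and \eqref{many} yields $\|g_1\|_2^2\ll L^{-A}$.
Combining this with \eqref{HM} we obtain

\begin{prop}\label{mean}
Assume Hypothesis K and \eqref{par2}. For any fixed $A$ and any measurable
$\cU\subset[-T,T]$ we have
$$
\int_{\cU}|B(t)C(t)|^2dt\ll L^{-A}+L\sup_{t\in\cU}|C(t)|^2 .
$$
\end{prop}

\section{\bf Proof of Theorem 1.}

Let $f=\beta*c$ be as in Proposition \ref{red}. It is bounded and supported on
$[X,4X]$, where $X=MN$. Put $H=\min(x^{\varepsilon},z_1^{1/2})$ and
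$$
F(\alpha)=\sum_uf(u)e(\alpha u),\qquad
S(\alpha)=\sum_{u\le3x}\Lambda(u)e(\alpha u).
$$
Then
\begin{equation}\label{circle}
\sum_uf(u)\Lambda(h\pm u)=\int_0^1S(\alpha)F(\mp\alpha)e(-\alpha h)\,d\alpha .
\end{equation}
Let $Q=L^{32}$ and $T_0=L^{62}$. The major arcs are $|\alpha-a/q|\le T_0/X$
with $q\le Q$ and $(a,q)=1$. Their complement is ${\mathfrak m}$. We shall show
that for every $\alpha_0$
\begin{equation}\label{local}
\int_{\alpha\in{\mathfrak m},\ |\alpha-\alpha_0|\le1/H}|F(\alpha)|^2d\alpha
\ll xL^{-30}.
\end{equation}

We need a standard passage from additive to multiplicative characters. For
bounded $a_u$ supported on $[X,4X]$ and $T\ge T_0$,
\begin{equation}\label{mellin}
\int\limits_{T_0\le|\theta|X\le T/100}\Bigl|\sum_ua_ue(\theta u)\Bigr|^2d\theta
\ll\frac1X\int\limits_{T_0\le|t|\le T}\Bigl|\sum_ua_uu^{it}\Bigr|^2dt+\frac X{T_0}.
\end{equation}
The same holds with both lower limits removed. To see this, take a smooth
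$\phi_0$ supported on $[1/2,5]$ and equal to one on $[1,4]$, and expand
$\phi_0(u/X)e(\theta u)$ by Mellin inversion. Partial integration shows that
the transform is $O((|t|+|\theta|X)^{-3})$ unless
$|\theta|X<|t|<100|\theta|X$. This restricts the range of $t$ as stated, and
two applications of Plancherel's formula give \eqref{mellin}.

Choose $q\le H^{1/2}$ and $(a,q)=1$ with $|\alpha_0-a/q|\le1/(qH^{1/2})$.
Suppose first that $q\le Q$. The support of $f$ is prime to $q$, so
$$
|F(a/q+\theta)|^2\le\sum_{\chi\ ({\rm mod}\ q)}
\Bigl|\sum_uf(u)\chi(u)e(\theta u)\Bigr|^2 ,
$$
and in \eqref{local} we have $T_0/X\le|\theta|\le2H^{-1/2}$. We apply
\eqref{mellin} with $T=XH^{-1/3}$. Then we apply Proposition \ref{mean} to
$\beta\chi$ and $c\chi$, with $H^{1/3}$ in place of $H$. The
Vinogradov--Korobov region gives, for any fixed $A$,
$$
\frac1N\sum_nc(n)\chi(n)n^{it}\ll|t|^{-1}+L^{-A},\qquad1\le|t|\le x
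$$
(see [MRT], Section 2). So each character contributes $O(xL^{-62})$, and
\eqref{local} follows.

Suppose next that $Q<q\le H^{1/2}$. This case needs no hypothesis. We apply
\eqref{mellin}, without lower limits, to $a_u=f(u)e(\alpha_0u)$ with
$T=100X/H$. Gallagher's lemma gives
$$
\int_{-T}^T\Bigl|\sum_ua_uu^{it}\Bigr|^2dt\ll
T^2\sum_{u,u'}a_u\bar a_{u'}\max\Bigl(0,\frac1T-\Bigl|\log\frac u{u'}\Bigr|\Bigr).
$$
Write $u=mn'$ and $u'=m'n$. Then $u/u'$ is the ratio of the slopes $m/n$ and
$m'/n'$ of the vectors $v=(m,n)$ and $v'=(m',n')$. With
$\xi(v)=\beta(m)c(n)$ the right side becomes
$$
T^2\int\sum_{v,v'}\xi(v)\overline{\xi(v')}\,
e\bigl(\alpha_0\det(v,v')\bigr)\frac{dy}y ,
$$
where both slopes lie in $(y,ye^{1/T}]$. These vectors are among those counted
by $\nu_{\cM}(y)$. By Proposition \ref{cells} the irregular $y$ contribute
$O(X^2H^{-1/3})$. For regular $y$ we use the basis $e_1,e_2$, in which
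$\det(v,v')=\pm(a_1a_2'-a_1'a_2)$ with $a_i,a_i'\ll\lambda_i^{-1}$. The kernel
is then a tensor product of two matrices of the shape
$(e(\pm\alpha_0a_1a_2))$. By Vinogradov's estimate for bilinear forms ([IK],
Chapter 13) its norm is
$$
\ll\Bigl(\frac1{q\lambda_1\lambda_2}+\frac1{\lambda_1}+q\Bigr)L
\ll\Bigl(\frac1q+H^{-1/4}\Bigr)HL .
$$
As there are $O(H)$ vectors, the regular $y$ contribute $O(X^2L/Q)$. This
proves \eqref{local}.

Now majorize the characteristic function of $\cH$ by a Fej\'er kernel whose
transform is supported on $\|\alpha\|\le1/Y\le1/H$. We have $\int|S|^2\ll xL$
and $\int|F|^2\ll x$. So \eqref{local} and Cauchy's inequality give
\begin{align*}
\sum_{h\in\cH}\Bigl|\int_{\mathfrak m}S(\alpha)F(\mp\alpha)e(-\alpha h)\,d\alpha\Bigr|^2
&\ll Y\cdot xL^{1/2}\cdot(xL)^{1/2}(xL^{-30})^{1/2}\\
&=Yx^2L^{-14}.
\end{align*}
Hence ${\mathfrak m}$ contributes $O(xYL^{-7})$ to $E(f)$.

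On the major arcs the Siegel--Walfisz theorem, applied to $\Lambda$ and to $c$,
gives
$$
S\Bigl(\frac aq+\theta\Bigr)=\frac{\mu(q)}{\varphi(q)}\sum_{u\le3x}e(\theta u),
\qquad F\Bigl(\frac aq+\theta\Bigr)=\frac{\mu(q)}{\varphi(q)}F(\theta),
$$
up to errors $O(xL^{-A})$ for any $A$. Extending the integral in $\theta$ to
the whole circle changes it by $O(xT_0^{-1/2})$. Since $1\le h\pm u\le3x$ on
the support of $f$, the major arcs contribute to \eqref{circle}
$$
\sum_{q\le Q}\frac{\mu^2(q)}{\varphi^2(q)}c_q(h)\sum_uf(u)+O(xL^{-30}),
$$
where $c_q(h)$ is the Ramanujan sum. The sum over $q$ is
$\fS(h)+O(\tau(h)L/Q)$, and $\sum_{h\in\cH}\tau(h)\ll YL$ by [Sh]. Therefore
$E(f)\ll xYL^{-6}$. In view of Proposition \ref{red}, Theorem 1 is proved.

\end{document}
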